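\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathsf{E}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\pred}{\mathrm{pred}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator*{\avg}{avg}

\title{Near-Optimal Size-Degree Trade-offs for Sums-of-Squares,\\
Sherali-Adams and Resolution from Black Pebbling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct CNF formulas of constant width over $O(n)$ variables that have
polynomial-size resolution refutations, but whose smallest sums-of-squares
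refutations of degree $D$ have size $2^{\widetilde\Theta(n/D)}$, simultaneously
for all $D$ from about $\sqrt n$ to about $n$. The same curve holds for
Sherali-Adams, for resolution, and for polynomial calculus over the reals.
Thus none of these systems can convert small size into small degree without an
exponential blow-up. Up to logarithmic factors in the exponent, no formula with
a short resolution refutation has a worse curve. As far as we know, these are
the first such trade-offs for Sherali-Adams and sums-of-squares, and the first
with a matching exponent for any of the four systems.
\end{abstract}

\section{Introduction}

In several standard proof systems a small refutation can be converted into one
of low degree, but the converted refutation is no longer small. This paper
determines the cost of such conversions with the help of the black pebble game.
We review both subjects before stating the results.

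\subsection{Proof Complexity}

A refutation of a CNF formula is a certificate that the formula is
unsatisfiable. \emph{Resolution} refutations work with clauses.
\emph{Polynomial calculus} refutations formalize Gr\"obner basis computations,
while \emph{Sherali-Adams} and \emph{sums-of-squares (SOS)} refutations
correspond to the hierarchies of linear and semidefinite programming
relaxations. The \emph{size} of a refutation counts its clauses or monomials.
Its \emph{degree}, called \emph{width} in resolution, bounds how many variables
occur together in one of them.

The two measures are closely linked. A formula over $n$ variables that is
refutable in degree $D$ is refutable in size $n^{O(D)}$, and this cannot be
improved in general \cite{ALN16,LN17}. Conversely, a $k$-CNF formula that is
refutable in size $S$ is refutable in degree $O(\sqrt{n\log S}+k)$. This was
proved for polynomial calculus in \cite{IPS99}, for resolution in \cite{BW01},
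for Sherali-Adams in \cite{PS12}, and for SOS in \cite{AH19}.

These conversions blow up the size exponentially. For resolution one can keep
track of the blow-up at every target width (Proposition~\ref{prop:bw}). If a
formula has a polynomial-size refutation, then for every
$D\ge C\sqrt{n\log n}$, with $C$ a large constant, it has a refutation of
width $D$ and size
\begin{equation}\label{eq:curve}
  2^{O((n/D)\log^2 n)} .
\end{equation}
The other three systems simulate resolution, so the same upper bound is
available to them. Could they do much better, perhaps keeping the size
polynomial?

Thapen \cite{Tha16} showed that in resolution some exponential blow-up is
necessary. De Rezende, Meir, Nordstr\"om and Robere \cite{dRMNR21} proved
size-degree trade-offs for Nullstellensatz. They asked about polynomial
calculus. They also asked whether, for any given small degree $t$, a formula can
be refutable in degree $t$, have a short refutation of much larger degree, and
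need size close to $n^{t}$ almost all the way up to that larger degree.
Lagarde, Nordstr\"om, Sokolov and Swernofsky \cite{LNSS20} extended Thapen's
theorem to polynomial calculus over every field. The formulas in
\cite{Tha16,LNSS20} have clauses of logarithmic width, and the exponents in
their lower bounds are polynomially smaller than the one in \eqref{eq:curve}.
For Sherali-Adams and SOS, we know of no earlier result showing that the
conversion must increase the size superpolynomially.

\subsection{Pebble Games}

In the \emph{black pebble game} on a directed acyclic graph (DAG), a vertex may
receive a pebble once all its predecessors carry one, and pebbles may be taken
off freely. The aim is to pebble the sink with few pebbles. The
\emph{pebbling formula} of a DAG says that the sources are true, that truth
propagates along the edges, and that the sink is false. Its Nullstellensatz
degree is at least the number of black pebbles needed \cite{BCIP02}. Its
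Nullstellensatz size and degree correspond exactly to time and space in the
reversible game \cite{dRMNR21}, and monomial calculus corresponds in a similar
way to the black game \cite{JT24}.

Pebbling formulas have linear-size resolution refutations of constant width,
so they give no size-degree trade-offs for the systems studied here. Suppose,
however, that each vertex is replaced by a disjunction of $c$ variables, as was
done for $c=2$ in \cite{BIW04}. There are then two natural ways to search for a
violated constraint. One can walk down from the sink, remembering that all $c$
variables of the current vertex are false. This needs much memory but few
cases. Or one can follow a black pebbling, remembering one true variable for
each pebble. This needs little memory but exponentially many cases. We show
that, for a suitable encoding, even SOS has no good compromise between the two.

\subsection{Our Contributions}

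Our main result is that the curve \eqref{eq:curve} is essentially right, at
every degree and in all four systems.

\begin{theorem}\label{thm:main}
There are constants $k,C$ and, for all large $n$, $k$-CNF formulas $F_n$ with
$O(n)$ variables and $n^{O(1)}$ clauses such that:
\begin{enumerate}
\item $F_n$ has a resolution refutation of size $n^{O(1)}$.
\item For every $D$ with $C\sqrt{n\log n}\le D\le n/\log^2 n$, the minimum size
of a refutation of $F_n$ of degree at most $D$ lies between
\[
  2^{\Omega(n/(D\log n))}\qquad\text{and}\qquad 2^{O((n/D)\log^2 n)}
\]
in each of resolution, polynomial calculus over $\mathbb R$, Sherali-Adams
and SOS.
\end{enumerate}
\end{theorem}

The lower bounds allow twin variables for negative literals and arbitrary real
coefficients. In particular, lowering the degree to the value
$C\sqrt{n\log n}$ promised by the conversion theorems raises the size from
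polynomial to $2^{\widetilde\Theta(\sqrt n)}$.

Theorem~\ref{thm:main} follows from a more precise statement,
Theorem~\ref{thm:precise}. For each $t$ up to about $\sqrt{n/\log n}$, it gives
a formula that is refutable in degree $O(t)$, together with a threshold
$c=\Theta(n/(t\log 2t))$. Degree $O(c)$ permits polynomial size, whereas a small
constant fraction of $c$ forces size $2^{\Omega(t)}$. Degree $c/n^{\eta}$ forces
size $n^{\Omega(\eta t)}$, which for constant $\eta>0$ is the most that is
possible. This answers the second question from \cite{dRMNR21} for our four
systems, with formulas and short refutations of fixed polynomial size in place
of near-linear size.

The proof has three parts. A random restriction that keeps $O(t)$ variables per
vertex turns a small refutation of degree well below $c$ into one of degree
$O(t)$. So we need a degree lower bound for vertices with only $O(t)$ variables.
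The closest earlier SOS degree bound for formulas with short resolution
refutations is Potechin's for the ordering principle \cite{Pot20}. It is about
the fourth root of the number of variables, which is too weak for a matching
exponent. One difficulty is that polynomials of degree $t$ approximate a
disjunction of $O(t)$ variables with exponentially small error.

The second part overcomes this by sending each implication through a long
\emph{chain} of clauses. Resolution crosses a chain in constant width, but a
signed measure can make the implication fail while being positive semidefinite
up to a far smaller error. The design of the chains follows the coefficient
lower bound for Sherali-Adams by G\"o\"os et al.\ \cite{GHJ22}, who hide a path
among many others and iterate. We need a semidefinite version of this
(Lemma~\ref{lem:chain}), and above all a way to remove the remaining error
exactly. That is where black pebbling enters
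(Section~\ref{sec:outer}).

The chains use too many variables. The third part replaces these by parities of
few variables, following Razborov's hardness condensation \cite{Raz16}. The
sparse random graph used in this step is the only non-explicit ingredient.

\subsection{Outline of This Paper}

Section~\ref{sec:prelim} contains the definitions. In Section~\ref{sec:degree}
we turn lower bounds for black pebbling into lower bounds on SOS degree, and in
Section~\ref{sec:tradeoffs} we derive the trade-offs. Section~\ref{sec:concl}
lists what remains open.

\section{Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$, and $\log$ is the binary logarithm. Variables take
values in $\{0,1\}$, and each variable $x$ has a twin $\overline x=1-x$. A
\emph{monomial} is a product of literals over distinct variables. For a clause
$C$, let $p_C$ be the product of the negations of its literals, so that $p_C=1$
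exactly when $C$ is falsified. All identities between polynomials are identities
of functions on the Boolean cube. The Boolean axioms are therefore free, which
only strengthens the lower bounds.

\subsection{Proof Systems}

An \emph{SOS refutation} of a CNF formula $F$ is an identity
\begin{equation}\label{eq:sos}
  \sum_{C\in F} r_C\,p_C \;=\; 1+\sum_j s_j^2
\end{equation}
with real polynomials $r_C,s_j$. In a \emph{Sherali-Adams refutation}, the
squares are replaced by nonnegative multiples of monomials. A \emph{polynomial
calculus refutation}, always over $\mathbb R$ here, is a sequence of polynomials
that ends with $1$. Each of them is some $p_C$, a linear combination of two
earlier ones, or an earlier one times a literal. A \emph{resolution refutation}
derives the empty clause from $F$ by the rule that infers $C\lor C'$ from
$C\lor x$ and $C'\lor\overline x$. We identify its clauses $C$ with the
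monomials $p_C$.

The \emph{size} of a refutation is the number of monomials, with repetitions, in
the polynomials just listed. In SOS we count the monomials of $s_j$ before
squaring. The \emph{degree} is the largest degree of a line, or of a summand in
the identity. A resolution refutation of size $S$ and width $w$ can be simulated
in the other three systems in size $\mathrm{poly}(S,n)$ and degree at most
$2w+2$, even if the Boolean axioms are charged for \cite{ABRW02,DMR09,ALN16}.
For polynomial calculus, degree $w+1$ suffices.

We describe resolution refutations as strategies for a \emph{Prover}
\cite{Pud00}, who queries variables and forgets answers until the remembered
values falsify a clause. An acyclic strategy with $S$ states, each remembering
at most $w$ values, gives a refutation of size $O(S)$ and width at most $w$.

\subsection{Pseudo-expectations and Quadratic Forms}

A \emph{signed measure} $\Phi$ assigns a real weight to each assignment, and
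$\Phi[p]$ is the weighted sum of the values of $p$. A
\emph{$d$-pseudo-expectation} for $F$ is a signed measure $\E$ such that
$\E[1]=1$, and $\E[q^2]\ge0$ and $\E[p_Cq]=0$ for all $C\in F$ and all $q$ of
degree at most $d$. The following is standard. The argument for polynomial
calculus is from \cite{Ber18}.

\begin{lemma}\label{lem:pe}
If $F$ has a $d$-pseudo-expectation, then in none of the four systems does it
have a refutation all of whose monomials have degree less than $d$.
\end{lemma}

\begin{proof}
For SOS, apply $\E$ to \eqref{eq:sos}. The same works for Sherali-Adams, since a
monomial equals its square. In a polynomial calculus refutation of degree at
most $d$, every line $p$ satisfies $\E[p^2]=0$. Indeed $p_C^2=p_C$, and by the
Cauchy-Schwarz inequality the property is preserved by linear combinations and
gives $\E[(ap)^2]=\E[p\cdot ap]=0$ when $a$ is a literal and $ap$ is a line.
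This contradicts $\E[1]=1$. Resolution reduces to polynomial calculus.
\end{proof}

Fix $d$, and let $\calP$ be the space of functions of degree at most $d$ in a
given set of variables. We use the same letter for a signed measure $\Phi$ and
for the quadratic form $q\mapsto\Phi[q^2]$ on $\calP$. We write $A\preceq B$ if
the form $B-A$ is positive semidefinite. A product of measures on disjoint sets
of variables induces the tensor product of the forms. The tensor product of the
spaces contains all functions of total degree at most $d$. The point mass at the
all-zero assignment is denoted by $Z$.

If $A\preceq B$ and $W\succeq0$, then $A\otimes W\preceq B\otimes W$. Applying
this one factor at a time, we see that if $W_i\succeq0$ and linear maps
$\Theta_i$ satisfy $W_i(\Theta_iq)\le W_i'(q)$ for all $q$, then
\begin{equation}\label{eq:tensor}
  \Bigl(\bigotimes\nolimits_i W_i\Bigr)
  \Bigl(\bigl(\textstyle\bigotimes_i\Theta_i\bigr)q\Bigr)
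  \le\Bigl(\bigotimes\nolimits_i W'_i\Bigr)(q)
  \qquad\text{for all } q .
\end{equation}

\subsection{Black Pebbling and Chained Pebbling Formulas}

All DAGs $G=(V,E)$ have in-degree at most $2$ and a single sink $v_*$, and
$\pred(v)$ is the set of immediate predecessors of $v$. A set of vertices is
\emph{$p$-reachable} if the black pebble game can get from the empty
configuration to this set without ever using more than $p$ pebbles. The
\emph{price} of $G$ is the least $p$ such that some $p$-reachable set contains
$v_*$.

\begin{theorem}[\cite{PTC77,HPV77}]\label{thm:ptc}
For every $p\ge2$ there is a DAG with $\Theta(p\log p)$ vertices whose price is
greater than $p$ and at most $O(p)$.
\end{theorem}

Let $d\ge3$, and put $R=40d^2$ and $h=2d+1$.

\begin{definition}[Stages and chains]
A \emph{stage} with \emph{outputs} $o_1,\dots,o_{R'}$ has variables $b_{l,i,j}$
for $l\in[h]$ and $i\in[R]$, where $j\in[R]$ if $l<h$ and $j\in[R']$ if $l=h$.
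We call $l$ the \emph{level} of the variable. Write $a_{l,i}=b_{l,i,1}$ for
$l\le h$, and $a_{h+1,j}=o_j$. The clauses of the stage are
\[
  \overline b_{l,i,j}\lor b_{l,i,j+1}\lor a_{l+1,j},
\]
where the middle literal is omitted for the last $j$. The variables
$a_{1,1},\dots,a_{1,R}$ are the \emph{inputs}. The variables and clauses with
$l=h$ are \emph{final}. The outputs do not count as variables of the stage.

A \emph{chain} of length $T$ consists of $T$ stages, the outputs of each being
the inputs of the next. Its inputs are those of its first stage. Its outputs,
final variables and final clauses are those of its last stage.
\end{definition}

One should think of a true variable as a token that must be passed on until it
arrives at an output.

\begin{definition}[Chained pebbling formula]
Let $g=|V|c^2$ and $T=10cg$. The $3$-CNF formula $\Psi(G,c,d)$ has a
\emph{block} of $c$ variables $x_{v,1},\dots,x_{v,c}$, called \emph{cells}, for
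each $v\in V$. For each pair $\gamma=(v,\tau)$ with $\tau\in[c]^{\pred(v)}$, it
contains a chain of length $T$ on fresh variables, with outputs
$x_{v,1},\dots,x_{v,c}$. It also contains the \emph{entry clause}
\[
  a^{\gamma}_{1,1}\lor\bigvee_{u\in\pred(v)}\overline x_{u,\tau_u},
\]
where $a^\gamma_{1,1}$ is the first input of this chain. Finally, it contains
the \emph{sink clauses} $\overline x_{v_*,i}$ for $i\in[c]$.
\end{definition}

There are at most $g$ cells and at most $g$ chains. The formula implies that a
block contains a true cell whenever the blocks of all its predecessors do.

\section{Black Pebblings and Pseudo-expectations}\label{sec:degree}

This section proves the degree lower bound. It holds even when only $2d+1$ cells
of each block are left.

\begin{theorem}\label{thm:degree}
Let $G$ have price greater than $6d$, and let $L_v\subseteq[c]$ be sets of size
$2d+1$. The formula obtained from $\Psi(G,c,d)$ by setting $x_{v,i}=0$ for all
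$v$ and all $i\notin L_v$ has a $d$-pseudo-expectation.
\end{theorem}

We first study one chain in isolation and then combine the chains.

\subsection{Losing a Token in a Chain}

In the next lemma, $\mu_{e,f}$ describes a token that enters at input $e$ and
leaves at output $f$. The signed measure $\nu_e$ describes a token that enters
and never leaves. It is positive semidefinite up to an error that is
exponentially small in the length of the chain.

\begin{lemma}\label{lem:chain}
Consider a chain of length $T\ge1$. For every input $e$ there are a signed
measure $\nu_e$, probability measures $\mu_{e,f}$ indexed by the outputs $f$,
and a form $Q_e\succeq0$, all on the variables of the chain, such that:
\begin{enumerate}
\item $\nu_e[1]=1$, and $\nu_e$ and all $\mu_{e,f}$ are supported on assignments
with $a_{1,e}=1$.
\item Every assignment in the support of $\mu_{e,f}$ satisfies all clauses of
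the chain once $o_f$ is set to $1$.
\item $\nu_e[p_Cq]=0$ for every non-final clause $C$ and every $q$ of degree at
most $d$. Also $\nu_e[bq]=0$ for every final variable $b$ and every $q$ of
degree at most $2d-1$.
\item $Q_e\preceq\mu_{e,f}$ for all $f$, and $\nu_e+2^{-T}Q_e\succeq0$.
\item $\avg_e\,(\nu_e+2^{-T}Q_e)\succeq Z/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{One stage.} For $K\in[R]$ we define a distribution $\omega_{e,K,f}$ with
$K$ tokens. Let $U_1\subseteq[R]$ be a uniformly random $K$-set containing $e$.
Let $\pi_1,\dots,\pi_{h-1}$ be independent uniformly random permutations of
$[R]$, and let $\pi_h$ be the constant map with value $f$. Put
$U_{l+1}=\pi_l(U_l)$, and set $b_{l,i,j}=1$ exactly when $i\in U_l$ and
$\pi_l(i)\ge j$. Then $a_{1,e}=1$, and all clauses hold once $o_f=1$.

Let $m$ be a nonempty product of at most $2d$ unnegated variables. For fixed
permutations, $m$ is either zero or the indicator of an event $J\subseteq U_1$
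with $1\le|J|\le\deg m$. This event has probability
$\prod_{i=1}^{|J\setminus\{e\}|}(K-i)/(R-i)$. Hence $\omega_{e,K,1}[m]$ is a
polynomial in $K$ of degree at most $\deg m$. If instead $U_1$ is a uniformly
random $K$-set, the probability is $\prod_{i=0}^{|J|-1}(K-i)/(R-i)$, which
vanishes at $K=0$. We draw two conclusions.
\begin{itemize}
\item[(a)] The polynomial $\avg_e\omega_{e,K,1}[m]$ vanishes at $K=0$.
\item[(b)] If $m$ contains a final variable, then $\omega_{e,K,1}[m]$ vanishes
at $K=0$.
\end{itemize}
For (b), note that $m$ has no variable on some level $l<h$. Write $m=m'm''$,
where $m'$ lies on the levels before $l$ and $m''\neq1$ on the levels after $l$.
The set $U_{l+1}$ is uniform and independent of the levels before $l$. So the
expectation of $m$ is the product of those of $m'$ and $m''$, and the second
factor vanishes at $K=0$.

We now extrapolate to zero tokens. As in \v{S}palek's dual polynomial for
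disjunction \cite{Spa08}, we use nodes that grow like squares: $K_0=1$ and
$K_j=10j^2\le R$ for $j\in[2d]$. The Lagrange coefficients
$\alpha_j=\prod_{i\ne j}K_i/(K_i-K_j)$ satisfy $\sum_j\alpha_jP(K_j)=P(0)$ for
every polynomial $P$ of degree at most $2d$. We have $\alpha_0>0$, and for
$j\ge1$
\[
  |\alpha_j|=\frac1{10j^2-1}\prod_{i\in[2d]\setminus\{j\}}\frac{i^2}{|i^2-j^2|}
  =\frac{1}{10j^2-1}\cdot\frac{2\,((2d)!)^2}{(2d-j)!\,(2d+j)!}\le\frac{2}{9j^2}.
\]
Thus $\alpha=\sum_{j\ge1}|\alpha_j|<1/2$. Define
\[
  \nu_e=\sum_{j=0}^{2d}\alpha_j\,\omega_{e,K_j,1},\qquad
  \mu_{e,f}=\sum_{j=1}^{2d}\frac{|\alpha_j|}{\alpha}\,\omega_{e,K_j,f}.
\]
Items 1--3 follow from the construction and (b). Moreover,
$\nu_e+\frac12\mu_{e,1}$ is a nonnegative measure.

Let $\mathcal I\subseteq\calP$ be spanned by the products of unnegated variables
that contain a final variable, and put
\[
  Q_e(q)=\min_{q'\in q+\mathcal I}\ \mu_{e,1}[(q')^2].
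\]
This is the squared distance to a subspace, so it is a positive semidefinite
form. For $q'\in q+\mathcal I$, (b) gives
$\nu_e[q^2]=\nu_e[(q')^2]\ge-\frac12\mu_{e,1}[(q')^2]$. Hence
$\nu_e+\frac12Q_e\succeq0$. Next, given $q$ and $f$, obtain $q'$ by substituting
$a_{h,i}$ for $b_{h,i,j}$ when $j\le f$, and $0$ when $j>f$. Then
$q'\in q+\mathcal I$ and $\mu_{e,f}[q^2]=\mu_{e,1}[(q')^2]$. So
$Q_e\preceq\mu_{e,f}$, and item 4 holds. By (a), the form $\avg_e\nu_e$ equals
$Z$, which gives item 5.

\emph{Adding a stage.} Let $\nu,\mu,Q$ belong to the first stage of a chain of
length $T+1$, and let $\nu',\mu',Q'$ belong to the remaining $T$ stages. With
$f$ ranging over $[R]$, define
\begin{gather*}
  \nu''_e=\tfrac12\,\nu_e\otimes Z+\tfrac12\avg_f\mu_{e,f}\otimes\nu'_f,\\
  \mu''_{e,f'}=\avg_f\mu_{e,f}\otimes\mu'_{f,f'},\qquad
  Q''_e=\avg_f\mu_{e,f}\otimes Q'_f .
\end{gather*}
Items 1 and 2 are immediate, and so is $0\preceq Q''_e\preceq\mu''_{e,f'}$.

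We check item 3. The non-final clauses of the first stage hold on the whole
support of $\nu''_e$. For a final clause $C$ of the first stage, $p_C$ is
divisible by a final variable of that stage. So $\nu_e\otimes Z$ annihilates
$p_Cq$, because $d+3\le2d$. Such a clause also holds on the support of
$\mu_{e,f}\otimes\nu'_f$, where input $f$ of the second stage is true. The
clauses and final variables of the later stages are handled by induction in the
second term. In the first term they are handled by the fact that the all-zero
assignment satisfies all clauses of a chain.

Finally, let $W_f=\nu'_f+2^{-T}Q'_f$. By induction, $W_f\succeq0$ and
$\avg_fW_f\succeq Z/2$. Therefore
\begin{align}
  \nu''_e+2^{-T-1}Q''_e
  &=\tfrac12\,\nu_e\otimes Z+\tfrac12\avg_f\mu_{e,f}\otimes W_f\label{eq:step}\\
  &\succeq\tfrac12\,\nu_e\otimes Z+\tfrac12\,Q_e\otimes\avg_fW_f
  \;\succeq\;\tfrac12\bigl(\nu_e+\tfrac12Q_e\bigr)\otimes Z\;\succeq\;0,\nonumber
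\end{align}
which is item 4. When \eqref{eq:step} is averaged over $e$, the first term
becomes $Z/2$ and the second stays positive semidefinite. This is item 5.
\end{proof}

\subsection{From Chains to Pebblings}\label{sec:outer}

We now prove Theorem~\ref{thm:degree}. For each chain of $\Psi(G,c,d)$, take
$\nu$, $\mu_f$ and $Q$ from Lemma~\ref{lem:chain} with $e=1$. Put
$\epsilon=2^{-T}$ and $P=\nu+\epsilon Q\succeq0$. The value of the form $P$ at
the constant function $1$ lies in $[1,2]$. Using the bilinear form of $P$,
define a linear functional $\lambda(q)=P(1,q)/P(1,1)$. By Cauchy-Schwarz,
\begin{equation}\label{eq:lambda}
  \lambda(1)=1\qquad\text{and}\qquad\lambda(q)^2\le P(q).
\end{equation}

In this subsection $x$ and $y$ denote assignments to the cells $x_{v,i}$ with
$i\in L_v$, all other cells being $0$. We write $|x|$ for the number of true
cells, $x_v$ for the block of $v$, and $\supp(x)=\{v:x_v\ne0\}$. The assignment
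$x$ \emph{triggers} the chain $\gamma=(v,\tau)$ if $x_{u,\tau_u}=1$ for all
$u\in\pred(v)$. In that case we define a signed measure and two positive
semidefinite forms on the variables of $\gamma$ by
\[
  \Phi_{x,\gamma}=\nu+\sum_fx_{v,f}\,\mu_f,\qquad
  A_{x,\gamma}=P+\sum_fx_{v,f}\,\mu_f,\qquad
  B_{x,\gamma}=A_{x,\gamma}+Q .
\]
If $x$ does not trigger $\gamma$, all three are $Z$. Let $\Phi_x$ be the product
of the point mass at $x$ and all the $\Phi_{x,\gamma}$. For a polynomial $q$ of
degree at most $d$, let $q|_x$ be the result of substituting $x$ for the cells,
and put
\[
  A_x(q)=\Bigl(\bigotimes\nolimits_\gamma A_{x,\gamma}\Bigr)(q|_x),\qquad
  B_x(q)=\Bigl(\bigotimes\nolimits_\gamma B_{x,\gamma}\Bigr)(q|_x).
\]
On a triggered chain, $\Phi_{x,\gamma}=A_{x,\gamma}-\epsilon Q$ as forms. Expand
the tensor product. Apart from $A_x$, each term is a positive semidefinite form
times a coefficient of absolute value at most $\epsilon$, and the sum of these
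forms is at most $B_x$. Hence
\begin{equation}\label{eq:almost}
  \Phi_x\succeq A_x-\epsilon B_x .
\end{equation}

Our pseudo-expectation is the normalization of
\[
  \Phi=\sum_{x\in\calX}\Phi_x,\qquad\text{where}\quad
  \calX=\{x:\ |x|\le3d\text{ and }\supp(x)\text{ is $6d$-reachable}\}.
\]
The all-zero assignment lies in $\calX$ and $\Phi_x[1]\ge1$, so $\Phi[1]>0$.

For $x\in\calX$, every clause $C$ satisfies $\Phi_x[p_Cq]=0$ when $\deg q\le d$.
The sink clauses hold because the price exceeds $6d$. An entry clause is
satisfied by $x$ if its chain is not triggered, and by item 1 of
Lemma~\ref{lem:chain} otherwise. The clauses of a chain hold under $Z$, and they
hold under $\mu_f$ when $x_{v,f}=1$. They are annihilated by $\nu$ according to
item 3, since $p_C$ is divisible by a final variable when $C$ is final.

It remains to prove $\Phi\succeq0$. We will bound the error terms $B_x$ in
\eqref{eq:almost} by main terms $A_y$ with $y\in\calX$. This takes two lemmas,
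one for each move of the pebble game. Let
\[
  \partial x=\{v:\ x_v=0\text{ and }\pred(v)\subseteq\supp(x)\}
\]
be the set of vertices on which a pebble could be placed.

\begin{lemma}[Placement]\label{lem:place}
For every $x$ we have $B_x\preceq4^g\sum_yA_y$, where $y$ ranges over the
assignments that are nonzero on every block in $\partial x$ and agree with $x$
on all other blocks.
\end{lemma}

\begin{proof}
Fix $q$ of degree at most $d$. For $y\ge x$, define $\mathbf F(y)$ from $q|_y$
by eliminating every chain that $x$ does not trigger. If $y$ triggers such a
chain, apply $\lambda$ to its tensor factor. Otherwise, evaluate its variables
at $0$. Thus $\mathbf F(y)$ is a polynomial in the variables of the chains
triggered by $x$.

Both functionals map the constant $1$ to $1$, so they affect a monomial of $q$
only through the chains that it mentions. For each chain, the choice of
functional depends on at most two cells of $y$. Hence $\mathbf F$ is a
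vector-valued polynomial of degree at most $2d$ in $y$.

Since $|L_v|>2d$, the alternating sum of $\mathbf F$ over all values of one
block $y_v$ with $v\in\partial x$ is zero. This expresses the value at $y_v=0$
as a signed sum of the values with $y_v\ne0$. Doing so for each
$v\in\partial x$ in turn gives $\mathbf F(x)=\sum_y\pm\mathbf F(y)$, where $y$
ranges over the at most $2^g$ assignments in the statement.

Let $\|\cdot\|^2$ be the tensor product of the forms $B_{x,\gamma}$ over the
chains triggered by $x$. Then $\|\mathbf F(x)\|^2=B_x(q)$. Consider a $y$ in the
sum. If $x$ triggers $\gamma=(v,\tau)$, then $y$ triggers it too, and
$y_{v,f}=1$ for some $f$. Since $Q\preceq\mu_f$, we get
$B_{x,\gamma}\preceq2A_{y,\gamma}$. On every other chain, the square of the
functional that we applied is at most $A_{y,\gamma}$, by \eqref{eq:lambda}. So
\eqref{eq:tensor} gives $\|\mathbf F(y)\|^2\le2^gA_y(q)$. The lemma follows by
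Cauchy-Schwarz.
\end{proof}

\begin{lemma}[Removal]\label{lem:remove}
For every $x$ we have
$A_x\preceq(16(c+1))^g\sum_{y\le x,\ |y|\le3d}A_y$.
\end{lemma}

\begin{proof}
The tensor product defining $A_x$ expands into at most $(c+1)^g$ products
$\bigotimes_\gamma W_\gamma$. Here $W_\gamma=Z$ if $x$ does not trigger
$\gamma=(v,\tau)$. Otherwise $W_\gamma$ is $P$, or some $\mu_f$ with
$x_{v,f}=1$. Fix one such product, denote it by $\|\cdot\|^2$, and fix $q$ of
degree at most $d$.

For $y\le x$, define a linear map on the polynomials $p$ in the variables of
$\gamma=(v,\tau)$ by
\[
  \Theta_{y,\gamma}\,p=
  \begin{cases}
    p(0)\cdot1&\text{if $y$ does not trigger $\gamma$,}\\
    \lambda(p)\cdot1&\text{if $y$ triggers $\gamma$, $W_\gamma=\mu_f$ and $y_{v,f}=0$,}\\
    p&\text{otherwise.}
  \end{cases}
\]
In each case $W_\gamma(\Theta_{y,\gamma}\,p)\le2A_{y,\gamma}(p)$. The first case
uses $W_\gamma(1)\le2$, and the second uses \eqref{eq:lambda}. In the third,
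$W_\gamma$ is a summand of $A_{y,\gamma}$. Put
$\mathbf F(y)=(\bigotimes_\gamma\Theta_{y,\gamma})(q|_y)$. Then
$\|\mathbf F(y)\|^2\le2^gA_y(q)$ by \eqref{eq:tensor}, and
$\|\mathbf F(x)\|=\|q|_x\|$.

Every $\Theta_{y,\gamma}$ fixes the constant $1$ and depends on at most three
cells of $y$. So $\mathbf F$ has degree at most $3d$ on the cube $\{y:y\le x\}$.
Its coefficient at a set of cells is an alternating sum of its values on the
subsets of that set. Summing the coefficients gives
$\mathbf F(x)=\sum_{y\le x,\,|y|\le3d}\beta_y\mathbf F(y)$ with
$|\beta_y|\le2^g$. Since $\sum_y\beta_y^2\le8^g$, Cauchy-Schwarz yields
$\|q|_x\|^2\le16^g\sum_yA_y(q)$. Now sum over the products.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Let $x\in\calX$. Apply Lemma~\ref{lem:place} to $x$, and then
Lemma~\ref{lem:remove} to each resulting term. Every assignment $y$ obtained in
this way has $|y|\le3d$ and $\supp(y)\subseteq\supp(x)\cup\partial x$. Starting
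from the at most $3d$ pebbles on $\supp(x)$, we can place at most $3d$ further
pebbles on $\supp(y)\cap\partial x$ and then remove those outside $\supp(y)$.
Hence $y\in\calX$.

The first lemma produces at most $2^g$ terms, and $|\calX|\le2^g$. Therefore
\[
  \sum_{x\in\calX}B_x\preceq(256(c+1))^g\sum_{y\in\calX}A_y .
\]
As $\epsilon=2^{-10cg}\le(256(c+1))^{-g}$, summing \eqref{eq:almost} over
$\calX$ gives $\Phi\succeq0$.
\end{proof}

\section{Size-Degree Trade-offs from Black Pebbling}\label{sec:tradeoffs}

The following theorem is the precise form of our trade-off.

\begin{theorem}\label{thm:precise}
There are constants $k$ and $\delta>0$ such that the following holds for all
large $n$ and all integers $t\ge1$ with $t^2\log(2t)\le\delta n$. There are a
number $c=\Theta(n/(t\log2t))$ and a $k$-CNF formula $F_{n,t}$, with $O(n)$
variables and $n^{O(1)}$ clauses, such that:
\begin{enumerate}
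\item $F_{n,t}$ has a resolution refutation of width $O(t)$, and hence of size
$n^{O(t)}$.
\item $F_{n,t}$ has a resolution refutation of size $n^{O(1)}$ and width $O(c)$.
\item Every refutation of $F_{n,t}$ of degree at most $D$ in resolution,
polynomial calculus over $\mathbb R$, Sherali-Adams or SOS has size at least
$\frac12(\delta c/D)^{t/4}$.
\end{enumerate}
All implied constants are absolute.
\end{theorem}

\subsection{Reducing the Number of Variables}

Put $\Delta=200$ and $d=4t+3\Delta$. Let $G$ be given by Theorem~\ref{thm:ptc}
with $p=6d$, and let $c$ be the largest multiple of $2d+1$ with $|V|c\le n$. If
$\delta$ is small enough, then $c\ge2d+1$ and $c=\Theta(n/(t\log2t))$.

Let $\Psi=\Psi(G,c,d)$. It has at most $n$ cells and at most $n^2$ chains. Each
chain has at most $10n^3$ stages, and each stage has $O(n^{5/2})$ variables. So
for large $n$ there are at most $n^8$ \emph{chain variables}, meaning variables
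other than cells. We will express them as parities of $m=\lceil n^{3/4}\rceil$
bits $z_1,\dots,z_m$. Let $r=n^{2/3}$.

\begin{lemma}\label{lem:expander}
For large $n$, there are sets $N(u)\subseteq[m]$ of size at most $\Delta$, one
for each chain variable $u$, with the following property. For every set $H$ of
at most $r$ chain variables, the symmetric difference $N(H)$ of the sets $N(u)$,
$u\in H$, satisfies $|N(H)|\ge|H|$.
\end{lemma}

\begin{proof}
For each $u$, draw $\Delta$ independent uniform samples from $[m]$, and let
$N(u)$ consist of the values drawn an odd number of times. Let $|H|=a\le r$. If
at most $(\Delta-1)a/2$ of the $\Delta a$ samples for $H$ repeat an earlier one,
then at least $a$ values are drawn exactly once. The probability of more repeats
is at most $2^{\Delta a}(\Delta r/m)^{(\Delta-1)a/2}$. By a union bound, the
total failure probability is at most
$\sum_{a\ge1}\bigl(n^82^\Delta(\Delta n^{-1/12})^{199/2}\bigr)^a=o(1)$.
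\end{proof}

Write $u(z)=\bigoplus_{j\in N(u)}z_j$. This substitution preserves
pseudo-expectations. The proof adapts the argument of Grigoriev \cite{Gri01} and
Schoenebeck \cite{Sch08} for systems of parities.

\begin{lemma}\label{lem:condense}
Let $\Psi'$ be a $3$-CNF formula over cells $x$ and chain variables $u$ that has
a $d$-pseudo-expectation. Let $F'$ be a CNF formula over $x$ and $z$. Suppose
that for every $C'\in F'$ we have $p_{C'}=p_C(x,u(z))\cdot q'(z)$ for some
$C\in\Psi'$ and some $q'$ of degree at most $3\Delta$. Then, for large $n$, $F'$
has a $2t$-pseudo-expectation.
\end{lemma}

\begin{proof}
Let $\E$ be the given pseudo-expectation. Put
$\chi_J(z)=\prod_{j\in J}(-1)^{z_j}$ and $\chi_H(u)=\prod_{u\in H}(-1)^u$. Call
$J\subseteq[m]$ \emph{short} if $J=N(H)$ for some $H$ with $|H|\le r/2$. By
Lemma~\ref{lem:expander}, this $H$ is unique and $|H|\le|J|$. For large $n$ we
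have $8t+6\Delta+3\le r/2$. Define $\E'$ by linearity from
\[
  \E'[q(x)\chi_J(z)]=
  \begin{cases}
    \E[q(x)\chi_H(u)]&\text{if $J=N(H)$ with $|H|\le r/2$,}\\
    0&\text{if $J$ is not short.}
  \end{cases}
\]
Clearly $\E'[1]=1$.

For positivity, let $q=\sum_Jq_J(x)\chi_J(z)$ have degree at most $2t$, so that
$\deg q_J+|J|\le2t$. On sets of size at most $2t$, write $J\sim J'$ if $J\sd J'$
is short. The set $H$ that witnesses this has size at most $4t$. Since
$8t\le r/2$, the relation $\sim$ is transitive, and so it is an equivalence
relation. Fix a representative $J_0$ in each class, and for $J$ in that class
write $J\sd J_0=N(H_J)$ with $|H_J|\le|J|+2t$. Then
\[
  \E'[q^2]=\sum_{\text{classes }\mathcal C}
  \E\Bigl[\Bigl(\sum_{J\in\mathcal C}q_J(x)\chi_{H_J}(u)\Bigr)^2\Bigr]\ge0,
\]
because the inner sums have degree at most $4t\le d$.

For the clauses, it suffices to show that $\E'$ annihilates
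$p_C(x,u(z))\,q(x)\chi_J(z)$ whenever $\deg q+|J|\le2t+3\Delta$. Expand $p_C$ in
the functions $\chi_Y(u)$, where $Y$ ranges over sets of chain variables of $C$,
so that $|Y|\le3$. If $J=N(H)$ is short, then each $J\sd N(Y)=N(H\sd Y)$ is
short. The value is then $\E[p_C\,q\,\chi_H]$, which is $0$ because
$\deg q+|H|\le d$. If $J$ is not short, then no $J\sd N(Y)$ is short. Otherwise
$J=N(H'\sd Y)$ with $|H'|\le|J|+3\Delta$, and $J$ would be short. So the value
is again $0$.
\end{proof}

To obtain size lower bounds, we give each bit $z_j$ many copies, as in the
relativization technique of \cite{ALN16}. A \emph{selector} with $\rho$
positions consists of variables $w_1,\dots,w_{\rho-1}$ and constants $w_0=1$ and
$w_\rho=0$. Position $i$ is \emph{selected} if $w_{i-1}=1$ and $w_i=0$. Every
assignment selects some position, and the Prover can find one by a scan that
uses constant memory. Setting $w_i=1$ exactly for $i<i^*$ selects $i^*$ and no
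other position.

Let $\rho=\lceil n^{1/4}\rceil$. For each $j\in[m]$, introduce a selector
$(w_{j,i})_i$ with $\rho$ positions, and copies $z_{j,1},\dots,z_{j,\rho}$. A
\emph{certificate} for $z_j=\beta$ is a partial assignment $w_{j,i-1}=1$,
$w_{j,i}=0$, $z_{j,i}=\beta$ for some $i$. A certificate for $u=\beta$ consists
of one certificate for each $z_j$ with $j\in N(u)$, such that the certified
values have parity $\beta$.

\begin{definition}
The formula $F_{n,t}$ is built as follows. Take a clause $C$ of $\Psi$, and for
each chain variable of $C$ take a certificate for the value that falsifies its
literal. For every such choice whose certificates are mutually consistent,
include the clause consisting of the cell literals of $C$ and the negations of
all literals in the certificates.
\end{definition}

This formula has at most $n+2m\rho=O(n)$ variables and width at most
$9\Delta+3$. It has at most $(2\rho)^{3\Delta}$ clauses for each clause of
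$\Psi$.

\subsection{The Two Refutations}

\begin{proof}[Proof of items 1 and 2 of Theorem~\ref{thm:precise}]
The Prover can \emph{read} a chain variable by finding a certificate for it.
This takes constant memory and $n^{O(1)}$ states.

Suppose that he remembers a true cell $x_{u,\tau_u}$ for every $u\in\pred(v)$.
He can then \emph{cross} the chain $(v,\tau)$ as follows. He reads its first
input, which must be true, or else he has falsified a clause. While holding a
true chain variable $b$, he reads the other variables of the clause that
contains $\overline b$. Unless this falsifies a clause, one of them is true, and
he keeps it and forgets the rest. In this way he either wins or arrives at a
true cell of $v$, and he uses only constant additional memory.

For item 1, the Prover follows a black pebbling of $G$ with $O(d)=O(t)$ pebbles,
and remembers one true cell for each pebbled vertex. He places a pebble by
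crossing a chain. A true cell of $v_*$ falsifies a sink clause.

For item 2, the Prover remembers that all cells of some vertex $v$ are false. He
starts by querying the cells of $v_*$. At $v$, he scans the block of each
predecessor in turn. If he finds a true cell, he keeps it and forgets the rest
of that block. If some block is entirely false, he moves to that predecessor and
forgets everything else. Otherwise he holds a true cell in every predecessor,
and he crosses the corresponding chain. This must falsify a clause, because the
block of $v$ is false. The memory used is $2c+O(1)$. A state is determined by
$v$, at most two true cells, a position in a scan or a chain, and $O(1)$
certificates. So there are $n^{O(1)}$ states.
\end{proof}

\subsection{The Size Lower Bound}

\begin{proof}[Proof of item 3 of Theorem~\ref{thm:precise}]
Let $\theta=D/(\delta c)$. We may assume that $D\ge1$ and $\theta<1$. Consider
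the following random restriction, with all choices independent and uniform.
\begin{itemize}
\item Split each block into $2d+1$ groups of equal size. Pick one \emph{live}
cell from each group, and set all other cells to $0$. Let $L_v$ be the set of
indices of the live cells of $v$.
\item For each $j\in[m]$, pick $i_j\in[\rho]$ and set the selector so that only
$i_j$ is selected. The copy $z_{j,i_j}$ is \emph{live}, and we rename it $z_j$.
All other copies get random values.
\end{itemize}

Let $\Psi'$ be $\Psi$ with the non-live cells set to $0$, and let $F'$ be the
restriction of $F_{n,t}$. A clause of $F_{n,t}$ survives only if all its
certificates use the positions $i_j$. What remains of it has at most $3\Delta$
variables $z_j$, and is falsified only when a corresponding clause of $\Psi'$ is
falsified by $(x,u(z))$. So Theorem~\ref{thm:degree} and
Lemma~\ref{lem:condense} apply, and $F'$ has a $2t$-pseudo-expectation for every
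outcome. By Lemma~\ref{lem:pe}, for every outcome some monomial of the
refutation remains nonzero and has at least $t$ live cells or at least $t$ live
copies.

Fix a monomial of degree at most $D$. Any $t$ given cells are all live with
probability at most $((2d+1)/c)^t$. Since $(2d+1)/t\le6\Delta+9$, the
probability that the monomial has $t$ live cells is at most
\[
  \binom Dt\Bigl(\frac{2d+1}{c}\Bigr)^t
  \le\Bigl(\frac{3(6\Delta+9)D}{c}\Bigr)^t\le\theta^{t},
\]
provided that $\delta\le1/(3(6\Delta+9))$.

Next, suppose that the monomial mentions $a$ copies. Each non-live copy kills it
with probability $1/2$, independently of the others. So the probability that it
survives with at least $t$ live copies is at most
\[
  \sum_{s\ge t}\binom as\rho^{-s}\,2^{-(a-s)}
  \le\Bigl(\frac2\rho\Bigr)^{t}\le\Bigl(\frac{16}{n}\Bigr)^{t/4}\le\theta^{t/4}.
\]
The last step uses $c\le n$ and $\delta\le1/16$. By a union bound, the size $S$
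of the refutation satisfies $2\theta^{t/4}S\ge1$.
\end{proof}

\subsection{One Formula for All Degrees}

The matching upper bound is the argument of Ben-Sasson and Wigderson
\cite{BW01}, with the size kept track of.

\begin{proposition}\label{prop:bw}
Suppose that a $k$-CNF formula $F$ with $n$ variables and $M$ clauses has a
resolution refutation of size $S$. Let $k\le w\le n$ and
$b=\lceil(2n/w)\ln S\rceil+1$. Then $F$ has a resolution refutation of width at
most $w+b$ and size at most $(S+M)(n+1)^b$.
\end{proposition}

\begin{proof}
Call a clause \emph{fat} if it has more than $w$ literals. If the refutation has
fat clauses, then some literal $a$ occurs in at least a $w/2n$ fraction of them.
Restrict the refutation by $a=1$, which removes these clauses, and transform it
recursively. The result gives a derivation of $\overline a$ from $F$, of the
same size and with width larger by at most one. From $\overline a$, derive the
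clauses of $F|_{a=0}$ in at most $M$ steps. Then recurse on the refutation
restricted by $a=0$.

A path in the recursion tree has at most $n$ edges. At most $b$ of them are of
the first kind, since $(1-w/2n)^bS<1$. So the width is at most $w+b$, and the
tree has at most $(n+1)^b$ leaves. Each leaf contributes at most $S$ clauses,
and each inner node at most $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Consider the formulas $F_{n,t}$ for all powers of two $t$ with
$t^2\log(2t)\le\delta n$. Rename their variables so that they all use the same
$O(n)$ variables. Take a new selector with one position for each $t$, and add to
every clause of $F_{n,t}$ the at most two literals that say that $t$ is not
selected. Let $F_n$ be the conjunction of all these clauses. The Prover refutes
$F_n$ in polynomial size by finding a selected $t$ and then using item 2 of
Theorem~\ref{thm:precise}.

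For the upper bound, apply Proposition~\ref{prop:bw} with
$w=\lfloor D/5\rfloor$. Then $b=O((n/D)\log n)$, which is at most $w$ if $C$ is
large enough. We get a resolution refutation of width at most $2D/5$ and size
$2^{O((n/D)\log^2n)}$. The other three systems simulate it in degree at most $D$
with polynomial overhead.

For the lower bound, let $t$ be the largest power of two with
$t\log(2t)\le\delta_1n/D$, where $\delta_1>0$ is a small constant. Then
$t=\Omega(n/(D\log n))$, and the threshold $c$ of $F_{n,t}$ satisfies
$\delta c\ge2D$. Also $t^2\log(2t)\le(\delta_1n/D)^2\le\delta n$, so $F_{n,t}$
is one of the formulas used. Fixing the new selector to select only $t$ turns
any refutation of $F_n$ into a refutation of $F_{n,t}$, without increasing size
or degree. By item 3 of Theorem~\ref{thm:precise}, its size is at least
$2^{t/4-1}$.
\end{proof}

\section{Concluding Remarks}\label{sec:concl}

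For formulas with short resolution refutations, we have shown that the worst
possible size at degree $D\ge C\sqrt{n\log n}$ is $2^{\widetilde\Theta(n/D)}$.
Passing from resolution to polynomial calculus over the reals, Sherali-Adams or
SOS does not improve this.

A factor $\log^3n$ separates the two exponents in Theorem~\ref{thm:main}. One
logarithm is lost because a DAG of price $t$ needs on the order of $t\log t$
vertices, so closing the gap probably requires leaving pebbling formulas behind.
We also do not know whether the upper bound \eqref{eq:curve} holds in SOS for
all formulas with polynomial-size SOS refutations.

Our lower bounds rest on positivity, and they say nothing about polynomial
calculus in positive characteristic. There the trade-off of \cite{LNSS20} is the
best that we know of. The lower bounds do apply to real Nullstellensatz with
twin variables, but we have not shown that our formulas have short
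Nullstellensatz refutations.

Finally, our formulas have large constant width and polynomially many clauses,
and they depend on a random choice. It would be interesting to obtain the same
curve for explicit $3$-CNF formulas of linear size.

\end{document}
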